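\documentclass[12pt]{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}
\def\AA{{\mathbf A}}\def\CC{{\mathbf C}}\def\QQ{{\mathbf Q}}\def\ZZ{{\mathbf Z}}
\def\cO{{\mathcal O}}\def\cD{{\mathcal D}}\def\cN{{\mathcal N}}
\def\ord{\operatorname{ord}}\def\vol{\operatorname{vol}}\def\lct{\operatorname{lct}}
\def\lla{\mathopen{\{\!\{}}\def\rra{\mathopen{\}\!\}}}
\def\me{\widetilde\alpha}

\begin{document}

\title[$p$-adic oscillatory integrals and the minimal exponent]{A van der Corput Lemma with the minimal exponent for $p$-adic oscillatory integrals, exponential sums, and singular Fourier transforms}
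\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $p$-adic oscillatory integral with analytic phase, in any number of variables, decays with every exponent below two thirds of the minimal exponent of the phase, uniformly under small perturbations. After a finite extension of the field, no such estimate holds with an exponent above twice the minimal exponent. We deduce bounds for exponential sums modulo $p^m$ which are uniform in $p$, the strong monodromy conjecture in a half plane for every polynomial over every $p$-adic field, and decay and restriction theorems for analytic manifolds.
\end{abstract}

\maketitle

\section{Introduction}

How fast an oscillatory integral
$$
I(\lambda)=\int_B\psi(\lambda f(x))\,|dx|
$$
over a $p$-adic ball $B$ tends to zero is a basic question in harmonic analysis on local fields and in the circle method. The analytic van der Corput Lemma of R.~Cluckers \cite{Cl} gives $|I(\lambda)|\le c|\lambda|^{-1/k}$ when a derivative of order $k$ of $f$ is bounded below. Its constant is stable under perturbation of $f$, and for this reason it yields decay and restriction theorems for manifolds of finite type. The exponent $1/k$ is optimal in one variable. In $n$ variables it can be too small by a factor $n$.

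The right exponent is expected to be the minimal exponent $\me(f)$ of M.~Saito, which is the smallest root of $b_f(-s)/(1-s)$, with $b_f$ the Bernstein--Sato polynomial. Over the reals the functional equation defining $b_f$ allows integration by parts, and decay with exponent $\me(f)-\varepsilon$ follows. No such argument exists over $\QQ_p$. The $p$-adic estimate would follow from Igusa's strong monodromy conjecture, taken with multiplicities. Its version uniform in $p$ is the form of Igusa's conjecture on exponential sums put forward by Cluckers and Nguyen \cite{CN}. When $\me(f)\le1$ the minimal exponent is the log canonical threshold, and these estimates are known \cite{Ig,CMN}. The open range is $\me(f)>1$, the case of rational singularities. There a log resolution typically has divisors whose individual contributions to $I(\lambda)$ are far too large, and these have to cancel.

In Theorem \ref{main} we prove, for every analytic phase $f$ over every finite extension of $\QQ_p$, that near a critical point
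$$
|I(\lambda)|\le c\,|\lambda|^{-\beta}\qquad\text{for all }\beta<\tfrac23\,\me(f),
$$
with one constant $c$ for all phases close to $f$ in the Gauss norm. By Proposition \ref{converse}, such an estimate for a polynomial $f$ fails for $\beta>2\me(f)$ once the field is large enough. So the minimal exponent determines the best exponent in the van der Corput Lemma up to a factor that is independent of the dimension, the degree and the prime. We do not prove the conjectured estimate, which has $1$ in place of $2/3$.

Theorem \ref{sums} is a version for exponential sums that is uniform in $p$. It gives half of the exponent asked for in \cite{CN} for all squareful moduli, and two thirds of it for cubes. Corollary \ref{poles} says that Igusa's zeta functions have only the trivial poles in the half plane ${\rm Re}(s)>-\frac23\me(f)$. Theorem \ref{manifold} contains the applications to manifolds.

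The proof does not try to exhibit the cancellation on a resolution. On balls of radius $|\lambda|^{-1/3}$ the phase is quadratic. Such a ball contributes only if it contains a point where $|\nabla f|\le\delta:=|\lambda|^{-2/3}$, up to constants when $p=2$. It is therefore enough to bound the volume of the $\delta^{1/2}$-neighbourhood of the set $\{|\nabla f|\le\delta\}$, and we show that this volume is at most $\delta^{\me(f)-\varepsilon}$. The exponent here is the exact one, as $f=x_1^2+\dots+x_n^2$ shows. The volume bound rests on the main new point of the paper, Proposition \ref{cell}: an embedded polydisc, however curved, which passes through a critical point and on which the phase varies by at most $\delta$ has volume at most about $\delta^{\me(f)}$. We derive this from Saito's direct image theorem for Hodge modules.

\subsection*{}
The closest earlier work is that of Cluckers and Musta\c t\u a \cite{CM}, who bound both $\me(f)$ and the $p$-adic decay exponent from below by $\lct(f,J_f^2)$, with $J_f$ the Jacobian ideal, and that of Nguyen \cite{Ng}, who obtains the exponent $(n-s)/(2d-2)$ for polynomials of degree $d$ whose leading form has a critical locus of dimension $s$. We know of no earlier lower bound for the decay exponent of a general phase which grows with $\me(f)$. Sharp results are available for special classes, such as nondegenerate polynomials \cite{DS} and weighted homogeneous isolated singularities \cite{NY}. For polydiscs defined by weights on the coordinates, Proposition \ref{cell} corresponds to an upper bound for $\me$ of Chen, Dirks and Musta\c t\u a \cite{CDM}. Stationary phase modulo $p^m$ by Gauss sums is classical \cite{DF}. Stability under perturbation is modelled on the theorem of Demailly and Koll\'ar for log canonical thresholds \cite{DK}.

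\section{Preliminaries}

Let $K$ be a finite extension of $\QQ_p$, with valuation ring $\cO$, uniformizer $\varpi$ and residue field of $q$ elements, and put $|\varpi|=q^{-1}$. On $K^n$ we use the maximum norm and the Haar measure giving $\cO^n$ volume $1$. The character $\psi$ is trivial on $\cO$ and nontrivial on $\varpi^{-1}\cO$. As in \cite{Cl}, $K\lla x\rra$ is the ring of power series in $x=(x_1,\dots,x_n)$ converging on $\cO^n$, $\|\cdot\|$ is the Gauss norm, and $\cO\lla x\rra$ is the unit ball. We fix an abstract embedding $K\subset\CC$. The invariants below do not depend on it.

\subsection{The minimal exponent}\label{facts}
Let $F$ be a nonconstant complex polynomial in $n$ variables, and let $b(s)$ be the local Bernstein--Sato polynomial of $F-F(P)$ at a point $P$. We write $\me_P(F)$ for the smallest root of $b(-s)/(1-s)$. It is a positive rational number if $P$ is a critical point, and $+\infty$ otherwise. For constant $F$ we put $\me_P(F)=0$. We abbreviate $\me_0$ to $\me$. We use the following facts, in which $F$ is critical at $0$ and $F(0)=0$.
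\begin{itemize}
\item[(M1)] The restriction of $F$ to a hyperplane through $0$ has minimal exponent at most $\me(F)$ \cite[Theorem E]{MP}.
\item[(M2)] $\me(F)\le n/2$ \cite[Theorem E]{MP}.
\item[(M3)] $\me(F(x)+G(x'))=\me(F)+\me(G)$ for disjoint sets of variables \cite{Sa94}, \cite[\S6]{MP}.
\item[(M4)] $\me(F)\ge\lct_0(F,J_F^2)\ge\frac12\lct_0(J_F)$ for $F\neq0$ \cite{CM}.
\end{itemize}
For a power series $f$ with Taylor polynomials $f_D$ of degree $D$ at $0$, we put $\me(f)=\limsup_D\me(f_D)$. This agrees with the above for polynomials. The limit exists by \cite[\S6]{MP}, but we do not need this.

\subsection{The $V$-filtration}\label{Vfacts}
Let $G\ne0$ be a regular function on a smooth complex variety $Y$. The direct image of $\cO_Y$ under the graph embedding of $G$ is
$$
B_G=\bigoplus_{j\ge0}\cO_Y\,\partial_\tau^j\delta .
$$
A vector field $\xi$ on $Y$ acts by
\begin{equation}\label{action}
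\xi(h\,\partial_\tau^j\delta)=\xi(h)\,\partial_\tau^j\delta-\xi(G)\,h\,\partial_\tau^{j+1}\delta .
\end{equation}
Write $F_kB_G$ for the sum of the terms with $j\le k$, and $V^\theta B_G$ for the decreasing rational filtration of Kashiwara and Malgrange along $\tau=0$. Morphisms of $\cD$-modules preserve the $V$-filtration. Let $k\ge0$ be an integer and let $0<\theta\le1$ be rational.
\begin{itemize}
\item[(V1)] If $G(P)=0$, then $\me_P(G)\ge k+\theta$ if and only if $\partial_\tau^k\delta\in V^\theta B_G$ near $P$ (Saito; see \cite[\S6]{MP}).
\item[(V2)] If $G=t^m$ for an analytic local coordinate $t$ and $m\geq1$, then $V^\theta B_G=\cD_Y\cdot t^{\lceil m\theta\rceil-1}\delta$ \cite[\S3]{Sa90}.
\end{itemize}
Now let $\pi:Y\to X$ be a surjective projective morphism of smooth varieties of dimension $N$, and let $G=F\circ\pi$. The direct image of $B_G$ is $R\pi_*C^\bullet$, where $C^\bullet$ is the de Rham complex with terms
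$$
C^{-j}=\Omega_Y^{N-j}\otimes B_G\otimes\pi^*\cD_X,\qquad 0\le j\le N.
$$
If $x$ is a system of local coordinates on $X$, the term $C^{-j}$ is the direct sum of the $\Omega_Y^{N-j}\otimes B_G\otimes\partial_x^\mu$ over multi-indices $\mu$. The subcomplex $F_kC^\bullet$ is obtained by replacing $B_G$ by $F_{k-j-|\mu|}B_G$ in each summand, and $V^\theta C^\bullet$ by replacing it by $V^\theta B_G$. Put $\cN=R^0\pi_*C^\bullet$. Saito's theorem that the direct image is strict for both filtrations \cite[3.3.17 and 5.3.1]{Sa88}, \cite[2.14]{Sa90} gives the following, at each point of $F^{-1}(0)$.
\begin{itemize}
\item[(V3)] The map $R^0\pi_*F_kC^\bullet\to\cN$ is injective. If $F_k\cN$ is its image, then $F_k\cN\cap V^\theta\cN$ is the image of $R^0\pi_*(F_kC^\bullet\cap V^\theta C^\bullet)$.
\end{itemize}

\section{Polydiscs through a critical point}

In this section the ground field is $\CC$. One should think of a tuple $\Psi\in\CC[[t,z]]^n$, with $z=(z_1,\dots,z_n)$, as a polydisc over $\CC((t))$ with centre $\Psi(t,0)$. The order of its Jacobian measures its volume.

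\begin{prop}\label{cell}
Let $g\in\CC[[t]][x]$ be such that $g(0,x)$ is critical at $x=0$, and let $\alpha$ be its minimal exponent there. Let $\Psi\in\CC[[t,z]]^n$ satisfy $\Psi(0,0)=0$, and put $\gamma(t)=\Psi(t,0)$. Suppose that, for some $m\ge1$,
$$
g(t,\Psi)-g(t,\gamma)-\nabla_xg(t,\gamma)\cdot(\Psi-\gamma)\ \in\ t^m\,\CC[[t,z]].
$$
Then
$$
\ord_t\det(\partial_z\Psi)(t,0)\ \ge\ m\alpha-\alpha-n-1 .
$$
\end{prop}

\begin{proof}
We may assume that $\alpha>0$ and that the determinant is nonzero. Replace $\Psi(t,z)$ by $\Psi(t,tz)$. This keeps the hypothesis, raises the order of the determinant by $n$, and makes the coefficient of each power of $t$ a polynomial in $z$. Truncating $g$ and $\Psi$ at a high power of $t$, we may then assume that both are polynomials. We must now show that $j:=\det\partial_z\Psi$ satisfies $\ord_tj(t,0)\ge m\alpha-\alpha-1$.

On $X=\AA^{n+1}$ consider
$$
F(t,x)=g(t,x)-g(t,\gamma(t))-\nabla_xg(t,\gamma(t))\cdot(x-\gamma(t)).
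$$
It lies in the square of the ideal of the curve $x=\gamma(t)$, so $dF$ vanishes along this curve. Moreover $F(0,x)=g(0,x)-g(0,0)$, so that $\me(F)\ge\alpha$ by (M1). Write $\alpha=k+\theta$ with $k\ge0$ an integer and $0<\theta\le1$. By (V1), $\partial_\tau^k\delta\in V^\theta B_F$ near $0$.

The map $(t,z)\mapsto(t,\Psi(t,z))$ from $\AA^{n+1}$ to $X$ is dominant. By resolution of singularities it extends to a projective morphism $\pi:Y\to X$, where $Y$ is smooth and contains $\AA^{n+1}$ as a dense open subset. Let $y_0$ be the origin of this open subset, let $G=F\circ\pi$, and use the notation of \ref{Vfacts}.

Pull-back of differential forms maps the complex $C^\bullet$ of the identity of $X$, which is a resolution of $\omega_X\otimes B_F$, to $\pi_*C^\bullet$. It therefore induces a map $\omega_X\otimes B_F\to\cN$ which is linear for $\cD_X$, $\tau$ and $\partial_\tau$, and which thus preserves the $V$-filtration. It sends $(dt\wedge dx)\otimes\partial_\tau^k\delta$ to the class of the global section
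$$
c=\pi^*(dt\wedge dx)\otimes\partial_\tau^k\delta\otimes1
$$
of $F_kC^0$. So the class of $c$ lies in $F_k\cN\cap V^\theta\cN$ near $0$. By (V3), the class of $c$ in the stalk of $R^0\pi_*F_kC^\bullet$ at $0$ comes from $R^0\pi_*(F_kC^\bullet\cap V^\theta C^\bullet)$. Restrict this equality of classes to the stalks of the complexes at $y_0\in\pi^{-1}(0)$. We find germs at $y_0$
$$
v\in F_kC^0\cap V^\theta C^0,\qquad w\in F_kC^{-1},\qquad\text{with}\quad c=v+dw .
$$

We compare the coefficients of $(dt\wedge dz)\otimes\partial_\tau^k\delta\otimes1$ in this identity. For $c$ the coefficient is $j$. For $v$ it is the coefficient $h$ of $\partial_\tau^k\delta$ in an element $u$ of $F_kB_G\cap V^\theta B_G$. The germ $w$ involves only $\partial_\tau^i\delta$ with $i\le k-1$. So by (\ref{action}) the coefficient for $dw$ lies in the ideal generated by the partial derivatives of $G$. These vanish on the line $z=0$, which $\pi$ maps to the curve $x=\gamma(t)$. Hence
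\begin{equation}\label{jh}
j(t,0)=h(t,0).
\end{equation}

It remains to see that $h$ is divisible by a high power of $t$. We may assume $h\ne0$. Let $m'\ge m$ be the order of $G$ along the divisor $t=0$. Near a general point of this divisor close to $y_0$ we can multiply $t$ by a unit to get an analytic coordinate $t'$ with $G=t'^{m'}$. Put $a=\lceil m'\theta\rceil-1$. By (V2), and since the other coordinate vector fields kill $t'^a\delta$, we can write there
$$
u=\sum_{l\le L}p_l\,\partial_{t'}^l(t'^a\delta),\qquad p_l\text{ holomorphic},\quad p_L\ne0 .
$$
By (\ref{action}), this element has degree exactly $L$ in $\partial_\tau$, with leading coefficient $(-m')^Lp_L\,t'^{a+L(m'-1)}$. Thus $L=k$, and $h$ vanishes along the divisor $t=0$ to order at least
$$
a+k(m'-1)\ \ge\ m'(k+\theta)-k-1\ \ge\ m\alpha-\alpha-1 .
$$
So the germ $h$ is divisible by this power of $t$, and (\ref{jh}) finishes the proof.
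\end{proof}

To treat families of phases we cut a polydisc by a fibre of the projection to the parameters. This never decreases the volume.

\begin{lem}\label{fibre}
Let $\Phi=(\Phi_1,\dots,\Phi_s)$ be holomorphic near the origin of $\CC\times\CC^s$, with $\det\partial_z\Phi=t^\nu\cdot\text{unit}$. Then there is a holomorphic germ $\zeta(t,z')$, with $z'\in\CC^{s-1}$ and with $\zeta(0,0)$ as close to $0$ as we like, such that $\Phi_s(t,\zeta)$ does not depend on $z'$ and the Jacobian of $(\Phi_1,\dots,\Phi_{s-1})(t,\zeta)$ with respect to $z'$ is $t^{\nu'}\cdot\text{unit}$, with $\nu'\le\nu$.
\end{lem}

\begin{proof}
Since $\Phi_s$ depends on $z$, we can write $\Phi_s=c(t)+t^l\varphi(t,z)$ with $\varphi(0,\cdot)$ nonconstant. Choose $z^0$ near $0$ with $d_z\varphi(0,z^0)\ne0$. Complete $t$ and $\varphi-\varphi(0,z^0)$ by functions $z'$ to a system of coordinates at $(0,z^0)$, and let $\zeta$ parametrize the set $\varphi=\varphi(0,z^0)$. In the new coordinates the last row of the Jacobian matrix of $\Phi$ is $(0,\dots,0,t^l)$. So the statement holds with $\nu'=\nu-l$.
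\end{proof}

We can now prove the inequality between numerical data that will control all our integrals. Let $g(x,y)$ be a polynomial on $\AA^n\times\AA^r$. Write $J$ for the ideal generated by $\nabla_xg$, and $H$ for the Hessian matrix of $g$ with respect to $x$. For $0\le j\le n$ write $I_j$ for the ideal of $j\times j$ minors of $H$, with $I_0=(1)$.

\begin{prop}\label{numerical}
Let $\sigma:W\to\AA^{n+r}$ be a morphism from a smooth variety of dimension $n+r$, and let $w\in W$ have image $(x_0,y_0)$. Suppose that, in local coordinates $u$ centred at $w$, the Jacobian of $\sigma$ and the pull-backs of $J$ and $I_j$ generate the ideals
$$
\Big(\prod u_i^{\nu_i-1}\Big),\qquad\Big(\prod u_i^{a_i}\Big),\qquad\Big(\prod u_i^{b_i}\Big).
$$
Then for every real $\alpha\le\me_{x_0}(g(\cdot,y_0))$ and every $i$ one has
$$
\nu_i+b_i\ \ge\ (\alpha+j/2)\,a_i .
$$
\end{prop}

\begin{proof}
If all $a_i$ are zero there is nothing to prove. So we may assume that $x_0=0$ is a critical point of $g(\cdot,y_0)$ and that $\alpha$ is its minimal exponent. Choose positive even integers $\kappa_i$, and put
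$$
\nu=\sum\kappa_i\nu_i,\qquad 2e=\sum\kappa_ia_i,\qquad b=\sum\kappa_ib_i .
$$
Substitute $u_i=t^{\kappa_i}(1+z_i)$ in $\sigma$. The resulting map has Jacobian $t^\nu\cdot\text{unit}$ with respect to $z$, and it is constant on $t=0$. Apply Lemma \ref{fibre} $r$ times, to the components $y$. We get a germ $(\Phi(t,z),y(t))$, now with $z\in\CC^n$, which equals $(0,y_0)$ on $t=0$. Put $g_t=g(\cdot,y(t))$. By construction:
\begin{itemize}
\item $\det\partial_z\Phi=t^{\nu'}\cdot\text{unit}$, with $\nu'\le\nu$;
\item $\nabla g_t(\Phi)$ is divisible by $t^{2e}$;
\item some $j\times j$ minor $\Delta$ of $H(\Phi,y(t))$ equals $t^b\cdot\text{unit}$.
\end{itemize}

For a constant $n\times n$ matrix $C$, thicken $\Phi$ to
$$
\Psi(t,z)=\Phi(t,z)+t^eCz,
$$
and put $\gamma=\Psi(t,0)=\Phi(t,0)$. The series $g_t(\Phi)-g_t(\gamma)$ is divisible by $t^{2e}$, because it vanishes for $z=0$ and its derivatives in $z$ are divisible by $t^{2e}$. The series $g_t(\Psi)-g_t(\Phi)$ is divisible by $t^{2e}$ by Taylor's formula, and so is $\nabla g_t(\gamma)$. Hence Proposition \ref{cell} applies with $m=2e$. With $A=\partial_z\Phi(t,0)$ and $c=\alpha+n+1$, it gives
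$$
\ord_t\det(A+t^eC)\ge2e\alpha-c\qquad\text{for all }C .
$$
Expand this determinant as a polynomial in $C$. The minors of $C$ of all sizes are linearly independent polynomials, and the coefficient of a $j\times j$ minor is $\pm t^{je}$ times the complementary minor of $A$. It follows that every minor of $A$ of size $n-j$ has order at least $2e\alpha-c-je$.

Differentiating $\nabla g_t(\Phi)$ shows that $H(\gamma,y(t))A$ is divisible by $t^{2e}$. Form the square matrix consisting of the $j$ rows of $H(\gamma,y(t))A$ indexed by the rows of $\Delta$, and of the $n-j$ rows of $A$ not indexed by the columns of $\Delta$. Its determinant is $\pm\Delta(t,0)\det A$. Laplace expansion along the first $j$ rows gives
$$
b+\nu\ \ge\ b+\nu'\ \ge\ 2ej+(2e\alpha-c-je)\ =\ 2e\,(\alpha+j/2)-c .
$$
Replacing $\kappa$ by large multiples removes the constant $c$. So
$$
\sum\kappa_i\big(\nu_i+b_i-(\alpha+j/2)a_i\big)\ge0
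$$
for all positive rational $\kappa$. Letting $\kappa$ tend to a basis vector proves the proposition.
\end{proof}

\section{Oscillatory integrals}

We return to the $p$-adic field $K$. The oscillation is used only once, in Lemma \ref{stationary}. Everything after that is an estimate for the volume of the following sets.

\begin{definition}
For $g\in\cO\lla x\rra$ and an integer $e\ge0$, put
$$
Z_e(g)=\{x\in\cO^n:\nabla g(x)\in\varpi^e\cO^n\},\qquad N_e(g)=Z_e(g)+\varpi^{\lceil e/2\rceil}\cO^n .
$$
\end{definition}

\begin{lem}\label{stationary}
Let $g\in\cO\lla x\rra$ and $|\lambda|=q^m$. Put $v=\ord(2)$, $k=\lceil m/3\rceil+v$ and $e=\lfloor2m/3\rfloor-2v$, and suppose that $e\ge0$. Then, for every union $B\subset\cO^n$ of cosets of $\varpi^k\cO^n$,
$$
\Big|\int_B\psi(\lambda g(x))\,|dx|\Big|\le\vol(N_e(g)\cap B).
$$
\end{lem}

\begin{proof}
It is enough to show that a coset $x_0+\varpi^k\cO^n$ with nonzero integral lies in $N_e(g)$. Let $H$ be the Hessian of $g$ at $x_0$. Since $3k\ge m$, the integrand at $x_0+\varpi^ky$ is a constant times
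$$
\chi(y)=\psi\big(\lambda\varpi^k\nabla g(x_0)\cdot y+\lambda\varpi^{2k}Q(y)\big),
$$
where $Q$ is a quadratic form with $Q(y+y')=Q(y)+Q(y')+y\cdot Hy'$. Let $R$ be the lattice of all $y'\in\cO^n$ with $\lambda\varpi^{2k}Hy'\in\cO^n$. For $y\in\cO^n$ and $y'\in R$ one has $\chi(y+y')=\chi(y)\chi(y')$. As the integral of $\chi$ is nonzero, $\chi=1$ on $R$. Squaring, and using $2Q(y')=y'\cdot Hy'$, we see that $2\lambda\varpi^k\nabla g(x_0)$ lies in the dual lattice of $R$. This dual lattice is $\cO^n+\lambda\varpi^{2k}H\cO^n$.

Hence there is $y\in\varpi^{k-v}\cO^n$ with $\nabla g(x_0)+Hy\in\varpi^{m-k-v}\cO^n$. Now $m-k-v=e$ and $2(k-v)\ge e$. So $x_0+y\in Z_e(g)$ by Taylor's formula, and the coset lies in $N_e(g)$.
\end{proof}

\begin{lem}\label{minors}
Let $g\in\cO\lla x\rra$, and let $\Delta_j(x)$ be the largest norm of a $j\times j$ minor of the Hessian of $g$ at $x$, with $\Delta_0=1$. For every ball $U\subset\cO^n$ of radius at least $q^{-\lceil e/2\rceil}$,
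$$
\vol(N_e(g)\cap U)\le\sum_{j=0}^nq^{je/2}\int_{Z_e(g)\cap U}\Delta_j(x)\,|dx| .
$$
\end{lem}

\begin{proof}
Put $h=\lceil e/2\rceil$. The set $N_e(g)\cap U$ is the disjoint union of the balls $B\subset U$ of radius $q^{-h}$ which meet $Z_e(g)$. For any $x\in B\cap Z_e(g)$, with Hessian $H$, Taylor's formula gives
$$
B\cap Z_e(g)=x+\{y\in\varpi^h\cO^n:Hy\in\varpi^e\cO^n\}.
$$
By the Smith normal form of $H$, the ratio $\vol(B)/\vol(B\cap Z_e(g))$ equals $\max_jq^{j(e-h)}\Delta_j(x)$. Integrate this identity over $x\in B\cap Z_e(g)$, use $e-h\le e/2$, and sum over $B$.
\end{proof}

\subsection{The volume of $N_e$}
We first estimate this volume on average over a family, and then for each member of the family. We use the following elementary bound. If $c_1,\dots,c_s$ are positive integers with $c_i\ge\beta a_i\ge0$, then
\begin{equation}\label{series}
\sum_{\kappa\in\ZZ_{\ge0}^s,\ \kappa\cdot a\ge e}q^{-\kappa\cdot c}\ \le\sum_{l\ge\beta e}(l+1)^{s-1}q^{-l}\ \le\ C(1+e)^{s-1}q^{-\beta e},
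\end{equation}
where $C$ depends only on $s$ and $\beta\geq0$.

\begin{prop}\label{average}
Let $g\in\cO[x,y]$ depend on $x$, with $y=(y_1,\dots,y_r)$, and write $g_y=g(\cdot,y)$. Let $(x_0,y_0)\in\cO^{n+r}$, and let $\alpha$ be a real number with $0\le\alpha\le\me_{x_0}(g_{y_0})$. Then there are balls $U\ni x_0$ and $V\ni y_0$ and a constant $C$ such that, for all $e\ge0$,
$$
\int_V\vol(N_e(g_y)\cap U)\,|dy|\le C(1+e)^{n+r-1}q^{-\alpha e}.
$$
\end{prop}

\begin{proof}
Let $\sigma:W\to\AA^{n+r}_K$ be a log resolution of the product of $J$ and of the nonzero ideals $I_j$. Each point $w\in W(K)$ over $(x_0,y_0)$ is the centre of a small polydisc, with coordinates $u$, on which the norms of the Jacobian, of $\nabla_xg$ and of the nonzero $\Delta_j$ are constant multiples of norms of monomials. Their exponents $\nu_i-1$, $a_i$ and $b_i$ satisfy the inequalities of Proposition \ref{numerical}. Since $\sigma$ is proper, finitely many of these polydiscs cover the inverse image of some $U\times V$.

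By the change of variables formula and (\ref{series}), with $c_i=\nu_i+b_i$ and $\beta=\alpha+j/2$, we get
$$
\int_V\int_{Z_e(g_y)\cap U}\Delta_j\,|dx|\,|dy|\le C(1+e)^{n+r-1}q^{-(\alpha+j/2)e}.
$$
Lemma \ref{minors} now gives the result for large $e$. The other $e$ are absorbed in the constant.
\end{proof}

\begin{prop}\label{uniform}
Let $f\in\cO[x]$ have degree at most $D$ and a critical point at $0$, and let $0<\alpha<\me(f)$. Then there are a ball $U\ni0$ and constants $l$ and $C$ such that
$$
\vol(N_e(g)\cap U)\le Cq^{-\alpha e}
$$
for all $e\ge0$ and all $g\in\cO[x]$ of degree at most $D$ with $g\equiv f\bmod\varpi^l$.
\end{prop}

\begin{proof}
Let $g_y$ be the polynomial of degree at most $D$ with coefficient vector $y\in\cO^r$, and let $f=g_{y_0}$. For an integer $L\ge1$ put
$$
G_y(x^1,\dots,x^L)=g_y(x^1)+\dots+g_y(x^L).
$$
Then $N_e(G_y)=N_e(g_y)^L$, and $\me(G_{y_0})=L\,\me(f)$ by (M3). Proposition \ref{average} gives balls $U$ and $V$ with
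$$
\int_V\vol(N_e(g_y)\cap U)^L\,|dy|\le C(1+e)^{nL+r-1}q^{-L\me(f)e}.
$$
The integrand is constant on cosets of $\varpi^e\cO^r$. So for large $e$ it is everywhere on $V$ at most $q^{re}$ times the right hand side. Take $L$-th roots, with $L$ so large that $\me(f)-r/L>\alpha$.
\end{proof}

\subsection{Van der Corput's Lemma}
We come to the main result. As in \cite{Cl}, the amplitude is the characteristic function of a ball. Schwartz--Bruhat amplitudes are finite linear combinations of these.

\begin{theorem}\label{main}
Let $f\in K\lla x\rra$ have a critical point at $0$, and let $\beta<\frac23\me(f)$ be positive. Then there are a ball $U\ni0$ and constants $\eta>0$ and $C$ such that
$$
\Big|\int_B\psi(\lambda g(x))\,|dx|\Big|\le C\,|\lambda|^{-\beta}
$$
for all $\lambda\in K^\times$, all balls $B\subset U$, and all $g\in K\lla x\rra$ with $\|g-f\|\le\eta$.
\end{theorem}

\begin{proof}
Multiplying $f$ by a constant, we may assume that $f\in\cO\lla x\rra$. Put $\alpha=3\beta/2$, and choose $D\ge2$ with $\alpha+n/D<\me(f_D)$. Apply Proposition \ref{uniform} to $f_D$ with the exponent $\alpha+n/D$. Shrink the resulting ball $U$ so that its radius is at most $q^{-l}$, and put $\eta=q^{-l}$.

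Let $\|g-f\|\le\eta$ and let $e$ be large. Partition $U$ into at most $q^{n(1+e/D)}$ balls $B'$ of radius $q^{-\lceil e/D\rceil}$. For each $B'$, let $g'$ be the Taylor polynomial of degree $D$ of $g$ at a point of $B'$. Then $g'\equiv f_D\bmod\varpi^l$, and $\nabla g\equiv\nabla g'\bmod\varpi^e$ on $B'$. As $D\geq2$, it follows that $N_e(g)\cap B'=N_e(g')\cap B'$. Summing the bound of Proposition \ref{uniform} over the balls $B'$ gives
$$
\vol(N_e(g)\cap U)\le Cq^{-\alpha e}.
$$

We may assume that $|\lambda|$ is large. Let $k$ and $e$ be as in Lemma \ref{stationary}. If $B$ has radius at least $q^{-k}$, that lemma bounds the integral by $Cq^{-\alpha e}\le C'|\lambda|^{-\beta}$. If $B$ is smaller, its volume is at most $|\lambda|^{-n/3}$. This suffices, since $\beta<n/3$ by (M2).
\end{proof}

The next result shows that the exponent in Theorem \ref{main} has the correct order of magnitude for every polynomial phase.

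\begin{prop}\label{converse}
Let $f\in K[x]$ be nonconstant with a critical point at $0$. After replacing $K$ by a finite extension, the conclusion of Theorem \ref{main} fails for every $\beta>2\me(f)$.
\end{prop}

\begin{proof}
We may assume $f(0)=0$. Put $c=\lct_0(J_f)$, so that $c\le2\me(f)$ by (M4). On a log resolution of $J_f$, choose a point over $0$ on a divisor which computes $c$, and enlarge $K$ so that the point and the divisor are defined over $K$. Integrating near this point shows that every ball $B\ni0$ satisfies
$$
\vol\{x\in B:|\nabla f(x)|\le q^{-e}\}\ge c_Bq^{-ce}\quad\text{for all }e\geq0,\text{ with }c_B>0 .
$$

Suppose the conclusion of Theorem \ref{main} holds with $\beta$, $U$ and $\eta$. Choose $l$ so that $g_a=f+a\cdot\nabla f$ satisfies $\|g_a-f\|\le\eta$ for all $a\in\varpi^l\cO^n$. By the valuative criterion, $f$ is integral over $(x_1,\dots,x_n)J_f$ in the local ring at $0$. So $|f|\le q^{-l}|\nabla f|$ on a small ball $B\subset U$ around $0$. The average over $a$ of $\int_B\psi(\lambda g_a)\,|dx|$ is the integral of $\psi(\lambda f)$ over the set
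$$
\{x\in B:|\lambda|\,q^{-l}|\nabla f(x)|\le1\},
$$
and $\psi(\lambda f)=1$ on this set. For large $\lambda$ the average is therefore at least a positive constant times $|\lambda|^{-c}$. Hence $\beta\le c\le2\me(f)$.
\end{proof}

\subsection{Exponential sums and poles}
Let $f\in\ZZ[x]$ be nonconstant with at least one complex critical point. As in \cite{CN}, let $\hat\alpha_f$ be the minimum of $\me_P(f)$ over $P\in\CC^n$, and for a primitive $N$-th root of unity $\xi$ put
$$
E_f(N,\xi)=\Big|N^{-n}\sum_{x\in(\ZZ/N\ZZ)^n}\xi^{f(x)}\Big| .
$$
Cluckers and Nguyen ask whether $E_f(N,\xi)\ll N^{-\hat\alpha_f+\varepsilon}$ for squareful $N$.

\begin{theorem}\label{sums}
There is a constant $C$, depending only on $f$, such that for all primes $p$, all $m\ge1$ and all $\xi$,
$$
E_f(p^m,\xi)\le C\,m^{n-1}\,p^{-\hat\alpha_f\lfloor2m/3\rfloor}.
$$
Consequently, for every $\varepsilon>0$, one has $E_f(N,\xi)\ll N^{-\hat\alpha_f/2+\varepsilon}$ for squareful $N$, and $E_f(N,\xi)\ll N^{-2\hat\alpha_f/3+\varepsilon}$ when $N$ is a cube.
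\end{theorem}

\begin{proof}
The sum is the norm of $\int_{\ZZ_p^n}\psi(\lambda f)\,|dx|$ for some $\lambda\in\QQ_p$ with $|\lambda|=p^m$. By Lemma \ref{stationary} it suffices to prove
\begin{equation}\label{allp}
\vol(N_e(f))\le C(1+e)^{n-1}p^{-\hat\alpha_fe}
\end{equation}
with $C$ independent of $p$. For each single $p$, this follows from Proposition \ref{average} with $r=0$ and the compactness of $\ZZ_p^n$. So we may assume that $p$ is large.

Fix a log resolution $W$ over $\QQ$ of the product of $J$ and of the nonzero $I_j$, with divisors $E_i$. For each $j$, Proposition \ref{numerical} at a complex point of $E_i$ gives $\nu_i+b_i\ge(\hat\alpha_f+j/2)a_i$. For large $p$ the resolution has good reduction, and we compute as in \cite{De}. The residue class of a point modulo $p$ lying on exactly the $E_i$ with $i\in I$ contributes at most
$$
p^{-(n-|I|)}\sum_{\kappa\in\ZZ_{\ge1}^I,\ \kappa\cdot a\ge e}p^{-\kappa\cdot(\nu+b)}
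$$
to $\int_{Z_e(f)}\Delta_j\,|dx|$. There are $O(p^{n-|I|})$ such points. Now (\ref{series}) and Lemma \ref{minors} give (\ref{allp}).

The last assertions follow from the Chinese remainder theorem, since $\lfloor2m/3\rfloor\ge m/2$ for $m\ge2$.
\end{proof}

For a nonconstant $f\in K[x]$, a Schwartz--Bruhat function $\phi$ and a character $\chi$ of $\cO^\times$, Igusa's zeta function is the meromorphic continuation of
$$
Z_\phi(s,\chi)=\int_{K^n}\phi(x)\,\chi({\rm ac}\,f(x))\,|f(x)|^s\,|dx| .
$$
The strong monodromy conjecture predicts that the real parts of its poles are roots of $b_f$.

\begin{cor}\label{poles}
Let $\alpha$ be the smallest root of $b_f(-s)/(1-s)$, or $+\infty$ if there is none. If $s_0$ is a pole of $Z_\phi(s,\chi)$ with ${\rm Re}(s_0)>-\frac23\alpha$, then $\chi$ is trivial, $q^{s_0+1}=1$, and the pole is simple. In particular the strong monodromy conjecture holds in this half plane, over every $p$-adic field.
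\end{cor}

\begin{proof}
The poles depend only on $\phi$ near $f^{-1}(0)$, and $f$ has finitely many critical values. So we may assume that every critical point $P$ in the support of $\phi$ has $f(P)=0$, and then $\me_P(f)\ge\alpha$. By Theorem \ref{main} at critical points, Lemma \ref{stationary} elsewhere, and compactness, the integral $\int\phi\,\psi(\lambda f)\,|dx|$ is $O(|\lambda|^{-\beta})$ for every $\beta<\frac23\alpha$.

By Igusa's theorem \cite{Ig}, in the form \cite[Corollary 1.4.5]{De}, this integral is for large $\lambda$ a finite linear combination of functions $\chi({\rm ac}\,\lambda)|\lambda|^{s_0}(\log|\lambda|)^i$. Every pole $s_0$ of $(q^{s+1}-1)Z_\phi(s,1)$, and of $Z_\phi(s,\chi)$ for nontrivial $\chi$, occurs in it. Hence all these poles have real part at most $-\frac23\alpha$. Finally, $-1$ is a root of $b_f$.
\end{proof}

\section{Singular Fourier transforms and restriction}

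The stability in Theorem \ref{main} is what is needed for manifolds, since there the phase varies with the direction of the frequency.

\subsection{}
Let $S$ be a compact open subset of a $K$-analytic manifold in $K^n$ of dimension $d<n$, with its induced measure $\mu_S$, as in \cite{Cl}. Write $S$ as a finite disjoint union of images of analytic isometries $\gamma$ defined on balls of $K^d$. Let $\alpha_S$ be the infimum of the minimal exponents at $x=0$ of the series
$$
y\cdot\gamma(x_0+x),
$$
taken over all charts $\gamma$, all points $x_0$ in their domains, and all $y\in K^n$ with $|y|=1$. If $S$ has type $k$, then $\alpha_S\ge1/k$, but $\alpha_S$ is often much larger. For the graph of a nonsingular form of degree $k\geq2$ in $d$ variables one has $\alpha_S\ge d/k$, by \cite[Theorem E]{MP} and the argument in \cite[\S2]{CN}.

\begin{theorem}\label{manifold}
Suppose that $\alpha_S>0$. For every positive $\beta<\frac23\alpha_S$ there is a constant $C$ with
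$$
|\widehat{\mu_S}(y)|\le C|y|^{-\beta}\qquad\text{for all nonzero }y\in K^n .
$$
Moreover, if $1\le\rho<2$ and the conjugate exponent satisfies $\rho'>2+3(n-d)/\alpha_S$, then there is a constant $A$ such that, for all Schwartz--Bruhat functions $h$ on $K^n$,
$$
\Big(\int_S|\widehat h|^2\,d\mu_S\Big)^{1/2}\le A\,\|h\|_{L^\rho(K^n)} .
$$
\end{theorem}

\begin{proof}
Fix a chart $\gamma$, a point $x_0$ and a vector $y_0$ with $|y_0|=1$. After a homothety in $x$, the series $y\cdot\gamma(x_0+x)$ converge on $\cO^d$, and they depend continuously on $y$ for the Gauss norm. If $x_0$ is critical for $y_0\cdot\gamma$, Theorem \ref{main} bounds the integral of $\psi(\lambda\,y\cdot\gamma)$ over any given small ball near $x_0$ by $C|\lambda|^{-\beta}$, for all $y$ near $y_0$. If $x_0$ is not critical, these integrals vanish for large $\lambda$ by Lemma \ref{stationary}. The first assertion follows from the compactness of the set of pairs $(x_0,y_0)$.

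For the second we use the argument of Tomas \cite{To}. It is enough to show that convolution with $\widehat{\mu_S}$ maps $L^\rho$ to $L^{\rho'}$. Let $T_0$ be convolution with the restriction of $\widehat{\mu_S}$ to $\cO^n$, and for $l\ge1$ let $T_l$ be convolution with its restriction to $|y|=q^l$. By the first assertion, $T_l$ has norm $O(q^{-\beta l})$ from $L^1$ to $L^\infty$. A ball of radius $q^{-l}$ has $\mu_S$-measure $O(q^{-dl})$, so the multiplier of $T_l$, and hence its norm on $L^2$, is $O(q^{(n-d)l})$. By interpolation, the norms from $L^\rho$ to $L^{\rho'}$ are summable in $l$ when $\rho'>2+2(n-d)/\beta$. Let $\beta$ tend to $\frac23\alpha_S$.
\end{proof}

\end{document}
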